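\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\def\Aut{\operatorname{Aut}}
\def\Hom{\operatorname{Hom}}
\def\GL{\operatorname{GL}}
\def\IMG{\operatorname{IMG}}
\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\CD{\mathcal{D}}
\def\hG{\widehat{G}}
\def\tH{\widetilde{H}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\begin{document}

\title{Iterated monodromy groups of self-coverings are linear}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the iterated monodromy group of every self-covering of a finite complex is linear over $\Q$. It acts by affine maps on a product of nilpotent $p$-adic Lie groups whose dimensions are bounded by that of the complex. The approach needs no expansion, regularity or asphericity. As a consequence, the question of Nekrashevych and Pete on strongly scale-invariant groups has a positive answer for self-coverings of finite complexes whose fundamental group has no non-abelian free subgroup, and for all self-coverings of finite $2$-complexes.
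\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Compact spaces that cover themselves have long linked dynamics with the theory of nilpotent groups. The model result is due to Shub and Gromov: a closed manifold with an expanding self-covering is homeomorphic to an infra-nilmanifold, see \cite{Gro}. The combinatorics of a self-covering $f$ is recorded by its \emph{iterated monodromy group} $\IMG(f)$, the quotient of the fundamental group that acts faithfully on the fibres of the iterates of $f$, cf.\ \cite{Nek}. Once branching is allowed, these groups become a source of exotic examples, such as groups of intermediate growth \cite{BP}.

Here we ask what remains of the Shub--Gromov picture for unbranched self-coverings when expansion is dropped. The best known form of this problem is a question that Nekrashevych and Pete raised after disproving a conjecture of Benjamini \cite[Question~1.1]{NP}. A finitely generated group $G$ is \emph{strongly scale-invariant} if it has an injective endomorphism $\varphi$ with image of finite index such that $\bigcap_k\varphi^k(G)$ is finite. Must such a group be virtually nilpotent? We speak of the \emph{topological case} when $\varphi$ is induced by a self-covering of a finite complex. This case contains the expanding maps, and also every group with a finite classifying space.

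Earlier progress restricts either the tower of subgroups or the group. Van Limbeek treated the case where all $\varphi^k(G)$ are normal \cite{vL1,vL2}. Hurder, Lukina and van Limbeek gave a positive answer when the point stabilisers in the closure of the monodromy group are finite \cite{HLvL}. Der\'e settled the virtually polycyclic case \cite{Der}, see also \cite{War}, and Der\'e and Pengitore extended this to virtually solvable groups of finite abelian rank \cite{DP}. These results do not cover, for instance, solvable fundamental groups of infinite rank or amenable ones that are not virtually solvable. They also do not describe the monodromy of a general self-covering.

Our setting can be phrased in the language of the work of Afsar, Brownlowe, Larsen and Stammeier on equilibrium states \cite{ABLS}. Their key idea is that a right LCM monoid with a generalised scale is governed by its core and by the action $\alpha$ of the core on core equivalence classes. An equilibrium state involves every level of the scale, yet it can be reconstructed from data on the core, and information passes from one level to the next by restriction. A self-covering gives rise to such a monoid, in which the core is the fundamental group and $\alpha$ is the monodromy action. We work with cohomology classes of finite covers. We show that a class on an arbitrarily deep level of the scale can be reconstructed from level zero, and later use restriction to propagate a congruence from the first level to all levels. What we take from \cite{ABLS} is the terminology and the description of this monoid; no result on $C^*$-algebras is needed.

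Our main result, Theorem~\ref{thm:main}, applies to every self-covering $f$ of a finite complex of dimension $n$. The monodromy action is affine on a product of torsion-free nilpotent $p$-adic Lie groups, each of dimension at most $n$, and $\IMG(f)$ embeds in some $\GL_m(\Q)$. The deck groups of all iterates of $f$ have rank at most $n$. The topological case of the question of Nekrashevych and Pete has a positive answer if the fundamental group contains no non-abelian free group, in particular if it is amenable, and also if $n\leq 2$. We do not settle the remaining topological case, where $n\geq3$ and free subgroups are present; there we only reduce the question to subgroups of $\GL_m(\Q)$. We make no claim about endomorphisms that do not come from self-coverings.

Several further ingredients are due to others. The splitting in Proposition~\ref{prop:split} is Reid's \cite{Rei}, and its use for self-coverings goes back to van Limbeek. The structure of contraction groups is taken from Gl\"ockner and Willis \cite{GW} and Wang \cite{Wan}. The limit in Section~\ref{sec:reconstruction} is a form of completed cohomology \cite{CE}, and the stabilisation argument there is familiar from the theory of ordinary parts. Lemma~\ref{lem:rank} adapts an exponent argument of Browder \cite{Bro}. The use of algebraic groups and twisted conjugacy in Section~\ref{sec:nilpotency} is in the spirit of \cite{Der,DP}.

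Section~\ref{sec:background} collects background, and Section~\ref{sec:setting} introduces the monoid of a self-covering. The main theorem is stated in Section~\ref{sec:mainthm}, where its proof is assembled, and illustrated in Section~\ref{sec:examples}. The steps of the proof occupy Sections~\ref{sec:reconstruction}--\ref{sec:nilpotency}. Some questions are listed in Section~\ref{sec:questions}.

\section{Background}\label{sec:background}

\subsection{Right LCM monoids}
A left cancellative monoid $S$ is \emph{right LCM} if any two principal right ideals are disjoint or meet in a principal right ideal. Its \emph{core} $S_c$ consists of those $a$ for which $aS$ meets every principal right ideal. We write $s\sim t$ if $sa=tb$ for some $a,b\in S_c$. Left multiplication defines an action $\alpha$ of $S_c$ on $S/_\sim$, see \cite[Lemma~3.9]{ABLS}. A \emph{generalised scale} is a homomorphism $N\colon S\to\N^\times$ as in \cite[Definition~3.1]{ABLS}; in particular, the fibre over each $r\in N(S)$ consists of exactly $r$ classes.

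\subsection{Contraction groups}
An automorphism $\theta$ of a totally disconnected locally compact group $C$ is \emph{contractive} if $\theta^k(x)\to1$ for every $x\in C$. Part (i) below combines Theorems~A and~B of \cite{GW} with the existence of composition series proved there, and part (ii) is \cite[Theorem~3.5]{Wan}.

\begin{thm}\label{thm:GW}
Suppose $C$ has a contractive automorphism $\theta$.
\begin{enumerate}[(i)]
\item $C$ is the direct product of a closed $\theta$-stable torsion subgroup $C_0$ and finitely many closed $\theta$-stable $p$-adic Lie groups $C_p$, for distinct primes $p$. If $C_0$ is nontrivial, then it has a subgroup isomorphic to $\bigoplus_{k<0}F\times\prod_{k\geq0}F$ for some finite simple group $F$.
\item Each $C_p$ is the group of $\Q_p$-points of a unipotent algebraic group.
\end{enumerate}
\end{thm}

A pro-$p$ group is \emph{poly-$\Z_p$ of length $m$} if it has a subnormal series of closed subgroups with $m$ factors, all isomorphic to $\Z_p$. A compact open subgroup of $C_p$ is poly-$\Z_p$ of length $\dim C_p$, and each of its closed subgroups is poly-$\Z_p$ of at most that length. To see this, intersect with a central series of $C_p$ whose factors are one-dimensional.

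\subsection{Cohomology of profinite groups}
We use two standard facts, see \cite[Chapter~I, \S\S1--4]{Ser}.
\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} Let $B$ be a closed subgroup of a profinite group $P$, and $R$ a finite ring. Under right translation by $B$, the module $C(P,R)$ of locally constant functions is coinduced from the trivial group, because $P\to P/B$ has a continuous section. Its higher cohomology therefore vanishes, and so does all its Tate cohomology if $B$ is finite.
\item\label{H2} If $B$ is poly-$\Z_p$ of length $m$, then $B$ has cohomological dimension $m$ and $H^m(B,\F_p)\cong\F_p$.
\end{enumerate}

\section{The setting}\label{sec:setting}

Only the homotopy class of a self-covering will matter, so we work with the following notion.

\begin{definition}\label{def:selfcover}
Let $X$ be a connected finite CW complex with a base point, and $G:=\pi_1(X)$. A based map $f\colon X\to X$ is a \emph{self-covering of degree $d\geq2$} if $\varphi:=f_*\colon G\to G$ is injective, $[G:\varphi(G)]=d$, and the lift of $f$ to the universal cover $\widetilde X$ is a homotopy equivalence.
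\end{definition}

A covering map $X\to X$ of degree $d\geq 2$ becomes a self-covering in this sense after a homotopy that makes it fix the base point. Our results hold for every choice of this homotopy. From now on we fix $X$, $f$, $G$, $\varphi$ and $d$ as above, and put $n:=\dim X$.

Let $S:=G\rtimes_\varphi\N$ with $(g,k)(h,l)=(g\varphi^k(h),k+l)$. By \cite[Subsection~5.6]{ABLS}, this is a right LCM monoid with core $G$ and generalised scale $N(g,k)=d^k$. The classes of scale $d^k$ are the cosets in $G/\varphi^k(G)$, and $\alpha$ is left translation. For a covering map, this is the monodromy action on the fibre of $f^k$. We put
\[
I:=\bigcap_{k\geq0}\varphi^k(G),\qquad K:=\ker\alpha,\qquad \IMG(f):=G/K .
\]
Thus $I$ is the stabiliser of the classes of all powers of $s:=(1_G,1)$, and $K$ is the largest normal subgroup of $G$ inside $I$.

If $g$ fixes the class of $s$, then $gs=s\varphi^{-1}(g)$, and we call $\varphi^{-1}(g)$ the \emph{restriction} of $g$. As in \cite[Section~9]{ABLS}, restriction carries information from one level to all levels.

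\begin{lemma}\label{lem:propagation}
Let $K'$ be a normal subgroup of $G$ with $K'\subset\varphi(G)$ and $\varphi^{-1}(K')\subset K'$. Then $K'\subset K$.
\end{lemma}
\begin{proof}
The assumptions give $K'\subset\varphi(K')$. Hence $K'\subset\varphi^k(K')\subset\varphi^k(G)$ for all $k$, and so the normal subgroup $K'$ lies in $I$.
\end{proof}

We next complete the core. Since $\varphi$ is an isomorphism onto a subgroup of finite index, it extends to an injective endomorphism of the profinite completion $\hG$ with open image of index $d$. We denote the extension by $\varphi$ as well. For an open subgroup $O\subset\hG$, let $G_O$ be its preimage in $G$. Then $G_{\varphi(O)}=\varphi(G_O)$. The following result is from \cite{Rei}, and we include its short proof.

\begin{proposition}\label{prop:split}
There is a decomposition $\hG=W\rtimes Q$ into closed subgroups with $\varphi(W)\subset W$ and $\varphi(Q)=Q$, and with the following properties:
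\begin{enumerate}[(i)]
\item Every neighbourhood of $1$ contains $\varphi^k(W)$ for large $k$.
\item $Q$ has a neighbourhood basis of open normal subgroups $Q_i$ with $\varphi(Q_i)=Q_i$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $O_i$ be the intersection of all open subgroups of index at most $i$. It is open and normal since $G$ is finitely generated, and $\varphi(O_i)\subset O_i$. On each finite group $\hG/O_i$, the sequence $\varphi^{k!}$ is eventually constant and idempotent. So $\epsilon:=\lim_k\varphi^{k!}$ is a continuous idempotent endomorphism commuting with $\varphi$. Put $W:=\ker\epsilon$ and $Q:=\epsilon(\hG)$.

In $\hG/O_i$, a power of $\varphi$ kills the image of $W$ and fixes the image of $Q$ pointwise. This gives (i) and $\varphi(Q)=Q$. The subgroup $Q_i:=Q\cap O_i$ is mapped into itself by the automorphism $\varphi|_Q$, and therefore onto itself.
\end{proof}

Since $\varphi^k(\hG)=\varphi^k(W)Q$, the classes of scale $d^k$ are the points of $W/\varphi^k(W)$. In particular $[W:\varphi(W)]=d$. Passing to the inverse limit identifies the boundary $\varprojlim G/\varphi^k(G)$ with $W$, and $\alpha$ extends to the affine action
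\begin{equation}\label{eq:affine}
(wq)\cdot y=w\,qyq^{-1}\qquad(w,y\in W,\ q\in Q)
\end{equation}
of $\hG$ on $W$. The kernel of \eqref{eq:affine} is the centraliser of $W$ in $Q$, and its preimage in $G$ is $K$.

\section{The main theorem}\label{sec:mainthm}

\begin{thm}\label{thm:main}
Let $f$ be a self-covering of degree $d\geq2$ of a connected finite complex $X$ of dimension $n$, and let $\varphi$ be the induced endomorphism of $G=\pi_1(X)$.
\begin{enumerate}
\item[(1)] $\IMG(f)$ acts faithfully by affine maps on $W=\prod_{p\mid d}W_p$, where $W_p$ is a torsion-free nilpotent $p$-adic analytic pro-$p$ group with $1\leq\dim W_p\leq n$.
\item[(2)] There are $m\geq1$, a homomorphism $\rho\colon G\to\GL_m(\Q)$ with kernel $K$, and $\tau\in\GL_m(\Q)$ such that $\rho(\varphi(g))=\tau\rho(g)\tau^{-1}$ for all $g\in G$. In particular, $\IMG(f)$ is linear over $\Q$.
\item[(3)] For every $k$, the deck group $N_G(\varphi^k(G))/\varphi^k(G)$ of $f^k$ is nilpotent, and each of its subgroups is generated by $n$ elements.
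\item[(4)] Suppose $\bigcap_k\varphi^k(G)$ is finite. If $G$ has no non-abelian free subgroup, or if $n\leq2$, then $G$ is virtually nilpotent.
\end{enumerate}
\end{thm}

\begin{proof}
Part (1) follows from \eqref{eq:affine}, Corollary~\ref{cor:padic} and Proposition~\ref{prop:dimension}. Part (2) is Proposition~\ref{prop:rational}.

For (3), we may compute the deck group in $\hG$. The normaliser of $\varphi^k(W)Q$ contains $Q$, so it equals $W'Q$ for a closed subgroup $W'\subset W$. The deck group is then $W'/\varphi^k(W)$. By (1), every closed subgroup of $W$ is a product over $p$ of nilpotent poly-$\Z_p$ groups of length at most $n$. It is therefore topologically generated by $n$ elements.

For (4), put $M:=\rho(G)$. We first note that $M$ is virtually solvable. If $G$ has no non-abelian free subgroup, then neither has $M$, and the Tits alternative \cite{Tit} applies. If $n\leq2$, then each $W_p$ has dimension $1$ or $n$. In the first case $Q$ acts on $W_p$ through an abelian group, and in the second through a finite group, by Proposition~\ref{prop:dimension}. So the claim follows from \eqref{eq:affine}.

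An element of $M$ that commutes with a positive power of $\tau$ lies in $\bigcap_k\tau^kM\tau^{-k}$. Since $K\subset\varphi^k(G)$ for all $k$, this intersection is the finite group $\rho(I)$. Corollary~\ref{cor:solvable} now shows that $M$ has a nilpotent subgroup of finite index. Let $G_1$ be its preimage in $G$. As $K\subset I$ is finite, the centraliser of $K$ in $G_1$ is nilpotent and has finite index in $G$.
\end{proof}

\begin{remark}
By (2) and the theorems of Tits, Milnor and Wolf, $\IMG(f)$ has either polynomial or exponential growth. This separates self-coverings from branched coverings such as $z^2+i$, see \cite{BP}. The nilpotency in (3) is close to results in \cite{Rei}; the point of (3) is the bound in terms of $n$.
\end{remark}

\section{Examples}\label{sec:examples}

\subsection{Groups with a finite classifying space}
If $X$ is aspherical, then every injective endomorphism of $G$ with image of finite index $d\geq2$ is induced by a self-covering. Moreover $G$ is torsion-free, so a finite $I$ is trivial. Theorem~\ref{thm:main} thus gives a purely algebraic statement.

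\begin{corollary}
A strongly scale-invariant group with a finite classifying space embeds in some $\GL_m(\Q)$. It is virtually nilpotent if it has no non-abelian free subgroup, or if the classifying space has dimension at most $2$.
\end{corollary}

\subsection{Torus bundles}
Let $\Lambda\subset\GL_r(\Z)$ be finitely generated, and let $Y$ be a closed smooth manifold with a surjection $\pi_1(Y)\to\Lambda$. Let $X$ be the associated flat $r$-torus bundle over $Y$, and let $f$ be fibrewise doubling. Then $W=\Z_2^r$, $I=\pi_1(Y)$ and $\IMG(f)=\Z^r\rtimes\Lambda$. So every finitely generated subgroup of $\GL_r(\Z)$ occurs inside an iterated monodromy group, and (2) cannot be improved to virtual solvability. When $Y$ is a point, the bounds in (1) and (3) are attained.

\subsection{Nilmanifolds}
Every nontrivial finite nilpotent group $D$ is a direct factor of a deck group as in (3). Write $D=\Gamma_0/\Gamma_1$ with $\Gamma_0$ free nilpotent of finite rank. Raising the free generators to the power $|D|$ embeds $\Gamma_0$ as a subgroup of finite index in $\Gamma_1$. This subgroup is subnormal, so there is a chain $\Gamma_0\rhd\Gamma_1\rhd\dots\rhd\Gamma_k\cong\Gamma_0$ of subgroups of finite index. The group $\Gamma_0\times\dots\times\Gamma_{k-1}$ is isomorphic to its normal subgroup $\Gamma_1\times\dots\times\Gamma_k$. The corresponding nilmanifold therefore covers itself with deck group $\prod_i\Gamma_i/\Gamma_{i+1}$.

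\subsection{Finite presentation is not enough}
Let $p$ be an odd prime and $A:=\F_p[x^{\pm1},(1+x)^{-1}]$. Let $\Z^2$ act on $A$ through multiplication by $x$ and $1+x$. The group $G:=A\rtimes\Z^2$ is finitely presented, since it arises from the group in \cite{Bau} by adding one relation. The endomorphism $\varphi(a,v):=((x-1)a,v)$ is injective with image of index $p$, and $I=\Z^2$. Hence $G/K$ contains the infinite torsion group $A$. Finitely generated subgroups of $\GL_m(\Q)$ are virtually torsion-free, so $\varphi$ is not induced by any self-covering of a finite complex.

\section{Reconstruction of cohomology classes}\label{sec:reconstruction}

Let $R$ be a finite ring. For an open subgroup $O\subset\hG$, let $X_O:=G_O\backslash\widetilde X$ be the associated finite cover. Consider the cochain complex
\[
\CD^*:=\Hom_{\Z G}\bigl(C_*(\widetilde X),C(\hG,R)\bigr),
\]
where $C_*$ denotes cellular chains and $G$ acts on $C(\hG,R)$ by left translation. Right translation makes $\CD^*$ a complex of discrete $\hG$-modules. It is concentrated in degrees $0,\dots,n$, and each term is a finite direct sum of copies of $C(\hG,R)$.

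By Shapiro's lemma, the $O$-invariant subcomplex of $\CD^*$ is the cellular cochain complex of $X_O$. So the cohomology of $\CD^*$ is
\[
\tH^j(R):=\varinjlim_O H^j(X_O;R),
\]
and classes coming from $X_O$ are fixed by $O$. Since every $X_O$ is connected, $\tH^0(R)=R$ with trivial action.

The next result plays the part that the reconstruction formula \cite[Lemma~7.5]{ABLS} plays for states. It is the only place where we use that $f$ is a homotopy equivalence on $\widetilde X$.

\begin{proposition}\label{prop:reconstruction}
Every class in $\tH^j(R)$ comes from $H^j(X_{WQ_i};R)$ for some $i$. In particular, $W$ acts trivially on $\tH^j(R)$.
\end{proposition}
\begin{proof}
By Proposition~\ref{prop:split}, the open subgroups $\varphi^k(WQ_i)=\varphi^k(W)Q_i$ form a neighbourhood basis of $1$ as $k$ and $i$ vary. Fix $i$, and put
\[
X_k:=X_{\varphi^k(WQ_i)},\qquad V_k:=H^j(X_k;R).
\]
Let $r_k\colon V_k\to V_{k+1}$ be pull-back along the covering $X_{k+1}\to X_k$. It suffices to show that each $v\in V_k$ has the same image in some $V_{k+a}$ as an element of $V_0$.

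The lift of $f$ to $\widetilde X$ descends to maps $f_k\colon X_k\to X_{k+1}$. These induce isomorphisms on all homotopy groups, so they give isomorphisms $f_k^*\colon V_{k+1}\to V_k$. They also commute with the covering maps, that is, $f_k^*r_k=r_{k-1}f_{k-1}^*$ for $k\geq1$. Put
\[
\iota_k:=f_0^*\cdots f_{k-1}^*\colon V_k\to V_0,\qquad \Phi:=f_0^*r_0\colon V_0\to V_0 .
\]
Then $\iota_{k+1}r_k=\Phi\iota_k$ for all $k$.

The group $V_0$ is finite because $X_0$ is a finite complex. Hence there is $a$ with $\Phi^a(V_0)=\Phi^{a+k}(V_0)$ for all $k$. Given $v\in V_k$, choose $v'\in V_0$ with $\Phi^a\iota_k(v)=\Phi^{a+k}(v')$. Applying $\iota_{k+a}^{-1}$ shows that $v$ and $v'$ have the same image in $V_{k+a}$.
\end{proof}

\section{Algebraic constraints}\label{sec:constraints}

The group $W$ acts trivially on the cohomology of $\CD^*$, while the terms of $\CD^*$ are coinduced. We now see that these two facts leave little room for $W$.

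\begin{lemma}\label{lem:rank}
If $W$ contains a subgroup $E\cong(\Z/p)^r$ for a prime $p$, then $r\leq n$.
\end{lemma}
\begin{proof}
We may assume $r\geq1$. Take $R=\Z/p^r$, and let $Z^j$ and $B^j$ be the cocycles and coboundaries of $\CD^*$. Let $e_j$ be the exponent of the Tate cohomology group $\widehat H^{-j}(E,Z^j)$. Since $Z^0=R$ with trivial action, we have $\widehat H^0(E,Z^0)=R/|E|R=R$, so $e_0=p^r$. Since $Z^n=\CD^n$, \ref{H1} gives $e_n=1$. We show that $e_j$ divides $pe_{j+1}$ for $0\leq j<n$, which proves the lemma.

By \ref{H1} and the exact sequence $0\to Z^j\to\CD^j\to B^{j+1}\to0$, we have
\[
\widehat H^{-j}(E,Z^j)\cong\widehat H^{-j-1}(E,B^{j+1}).
\]
The sequence $0\to B^{j+1}\to Z^{j+1}\to\tH^{j+1}(R)\to0$ yields an exact sequence
\[
H_{j+1}\bigl(E,\tH^{j+1}(R)\bigr)\to\widehat H^{-j-1}(E,B^{j+1})\to\widehat H^{-j-1}(E,Z^{j+1}).
\]
By Proposition~\ref{prop:reconstruction}, $E$ acts trivially on $\tH^{j+1}(R)$. The K\"unneth theorem shows that $H_i(E,\Z)$ is killed by $p$ for $i\geq1$. Since the universal coefficient sequence splits, the same holds for homology in positive degree with any trivial coefficients. So the group on the left is killed by $p$, as required.
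\end{proof}

Let $C$ be the direct limit of $W\xrightarrow{\varphi}W\xrightarrow{\varphi}\cdots$. As $\varphi(W)$ is open in $W$, this is a totally disconnected locally compact group containing $W$ as a compact open subgroup. By Proposition~\ref{prop:split}~(i), $\varphi|_W$ extends to a contractive automorphism $\theta$ of $C$.

\begin{corollary}\label{cor:padic}
We have $C=\prod_{p\mid d}C_p$ and $W=\prod_{p\mid d}W_p$. Here $C_p$ is a nontrivial unipotent group over $\Q_p$, and $W_p$ is a compact open subgroup of $C_p$.
\end{corollary}
\begin{proof}
Suppose the torsion factor $C_0$ in Theorem~\ref{thm:GW} is nontrivial. Then for some prime $p$ it contains a copy of $(\Z/p)^{n+1}$. A power of $\theta$ moves this finite group into $W$, contradicting Lemma~\ref{lem:rank}. So $C=\prod_pC_p$.

Compact subgroups of $C_p$ are pro-$p$, so $W$ is the product of its projections $W_p$. If $C_p$ is nontrivial, then $\varphi(W_p)$ is a proper subgroup of $W_p$. Since $[W:\varphi(W)]=d$, the primes that occur are exactly those dividing $d$.
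\end{proof}

Being the Sylow pro-$p$ subgroup of $W$, the group $W_p$ is normalised by $Q$. A continuous automorphism of $W_p$ is analytic, and its differential exponentiates to an automorphism of $C_p$. This automorphism extends the given one because roots in $C_p$ are unique. We thus obtain a continuous homomorphism $Q\to\Aut(C_p)=\Aut(\mathfrak c_p)$, where $\mathfrak c_p$ is the Lie algebra of $C_p$.

\begin{proposition}\label{prop:dimension}
For each $p\mid d$ we have $\dim W_p\leq n$. If equality holds, then $Q$ acts on $W_p$ through a finite group.
\end{proposition}
\begin{proof}
Take $R=\F_p$. For a closed subgroup $B\subset\hG$, \ref{H1} gives a spectral sequence
\begin{equation}\label{eq:ss}
E_2^{i,j}=H^i\bigl(B,\tH^j(\F_p)\bigr)\Longrightarrow H^{i+j}\bigl((\CD^*)^B\bigr),
\end{equation}
and the right-hand side vanishes in degrees above $n$. Let $e\geq0$ be maximal with $\tH^e(\F_p)\neq0$, and put $m:=\dim W_p$. For $B=W_p$, Proposition~\ref{prop:reconstruction} and \ref{H2} give
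\[
E_2^{m,e}=H^m(W_p,\F_p)\otimes\tH^e(\F_p)\neq0 .
\]
All terms with $i>m$ or $j>e$ vanish, so this term survives. Hence $m+e\leq n$.

Now let $m=n$. Then $e=0$, and \eqref{eq:ss} shows that $H^{n+1}(B,\F_p)=0$ for every closed subgroup $B$. Suppose the image of $Q$ in $\Aut(\mathfrak c_p)$ is infinite. As an infinite compact $p$-adic Lie group, it contains a copy of $\Z_p$. Lift a topological generator to $Q$, and let $Z$ be the Sylow pro-$p$ subgroup of the procyclic group generated by the lift. Then $Z\cong\Z_p$, and $B:=W_p\rtimes Z$ is poly-$\Z_p$ of length $n+1$. This contradicts \ref{H2}.
\end{proof}

\section{Construction of rational representations}\label{sec:construction}

The previous section makes $\IMG(f)$ linear over a product of $p$-adic fields. In this section we show that a small perturbation of this representation cannot change its kernel, and then perturb it to one with algebraic entries.

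\begin{lemma}\label{lem:padic rep}
For each $p\mid d$ there are a homomorphism $\rho_p\colon G\to\GL_{m_p}(\Z_p)$ and a matrix $\tau_p\in\GL_{m_p}(\Q_p)$ with the following properties:
\begin{enumerate}[(i)]
\item $\rho_p(\varphi(g))=\tau_p\rho_p(g)\tau_p^{-1}$ for all $g\in G$.
\item $\bigcap_p\ker\rho_p=K$.
\item There is $j\geq1$ such that $\varphi(G)$ contains every $g$ with $\rho_p(g)\equiv1\bmod p^j$ for all $p\mid d$.
\end{enumerate}
\end{lemma}
\begin{proof}
The group $C_p\rtimes\Aut(\mathfrak c_p)$ consists of the $\Q_p$-points of a linear algebraic group, so it embeds in some $\GL_{m_p}(\Q_p)$. The projection $W\to W_p$ and the action of $Q$ on $C_p$ define a continuous homomorphism $\rho_p$ from $\hG$ to this group. Its image is compact, so after a change of basis it lies in $\GL_{m_p}(\Z_p)$. Let $\tau_p$ be the image of $\theta|_{C_p}$.

The identity in (i) is clear on $W$. For $q\in Q$, both sides are automorphisms of $C_p$ that send $\varphi(y)$ to $\varphi(qyq^{-1})$ for $y\in W_p$. They agree on an open subgroup, and hence everywhere.

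The common kernel of the $\rho_p$ in $\hG$ is the centraliser of $W$ in $Q$, which gives (ii) by \eqref{eq:affine}. This kernel lies in the open subgroup $\varphi(\hG)$. It is also the intersection of the decreasing sequence of compact subgroups defined by the congruences in (iii). So one of these lies in $\varphi(\hG)$, and taking preimages in $G$ gives (iii).
\end{proof}

The following specialisation lemma is standard.

\begin{lemma}\label{lem:specialise}
Let $A\subset\Q_p$ be the subring generated by $a_1,\dots,a_l$, and let $j\geq1$. There is a ring homomorphism $\eta$ from $A$ to a number field inside $\Q_p$ such that $\eta(a_i)-a_i\in p^j\Z_p$ for all $i$.
\end{lemma}
\begin{proof}
Write the fraction field of $A$ as $\Q(x,y)$, where $x=(x_1,\dots,x_r)$ is a transcendence basis and $y$ has minimal polynomial $P(x,Y)$ over $\Q(x)$. Choose a nonzero polynomial $h$ such that $P$ has coefficients in $A_0:=\Q[x,h(x)^{-1}]$ and $A\subset A_0[y]\cong A_0[Y]/(P)$.

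Since $y$ is a simple root, the implicit function theorem applies. For $x'\in\Q^r$ close to $x$, we have $h(x')\neq0$, and $P(x',Y)$ has a root $y'\in\Q_p$ which tends to $y$ as $x'\to x$. Evaluation at $(x',y')$ is a homomorphism $A_0[y]\to\Q(y')$. By continuity, it has the required property once $x'$ is close enough to $x$.
\end{proof}

\begin{proposition}\label{prop:rational}
There are $\rho\colon G\to\GL_m(\Q)$ and $\tau\in\GL_m(\Q)$ such that $\ker\rho=K$ and $\rho(\varphi(g))=\tau\rho(g)\tau^{-1}$ for all $g\in G$.
\end{proposition}
\begin{proof}
Let $\rho_p$, $\tau_p$ and $j$ be as in Lemma~\ref{lem:padic rep}, and fix a finite symmetric generating set $\Sigma$ of $G$. For each $p\mid d$, apply Lemma~\ref{lem:specialise} to the entries of $\tau_p^{\pm1}$ and of the matrices $\rho_p(g)$ with $g\in\Sigma$. Applying the resulting homomorphism entrywise gives a representation $\rho_p'$ of $G$ and an invertible matrix $\tau_p'$, both over a number field in $\Q_p$. They satisfy
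\begin{equation}\label{eq:conj}
\rho_p'(\varphi(g))=\tau_p'\rho_p'(g)(\tau_p')^{-1}\qquad\text{for all }g\in G .
\end{equation}
Moreover $\rho_p'(g)$ is integral and congruent to $\rho_p(g)$ modulo $p^j$. This holds for $g\in\Sigma$ by construction, and therefore for all $g\in G$.

Put $K':=\bigcap_p\ker\rho_p'$. Then $K\subset K'$, because $\rho_p'$ is a specialisation of $\rho_p$. If $g\in K'$, then $\rho_p(g)\equiv1\bmod p^j$ for all $p$, so $g\in\varphi(G)$ by Lemma~\ref{lem:padic rep}~(iii). By \eqref{eq:conj}, its restriction $\varphi^{-1}(g)$ lies in $K'$ again. Lemma~\ref{lem:propagation} now gives $K'=K$. It remains to restrict scalars to $\Q$ and take the direct sum over $p$.
\end{proof}

\section{Nilpotency in the absence of free subgroups}\label{sec:nilpotency}

Throughout this section, $M$ is a subgroup of $\GL_m(\Q)$ and $\tau\in\GL_m(\Q)$ satisfies $\tau M\tau^{-1}\subset M$. We write $\psi$ for conjugation by $\tau$.

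\begin{proposition}\label{prop:fixed}
Let $F$ be a normal subgroup of $M$ that consists of unipotent matrices and satisfies $\psi(F)\subset F$. Suppose $g\in M$ has infinite order modulo $F$ and $\psi(g)\in gF$. Then $\psi$ fixes an element of infinite order in $M$.
\end{proposition}
\begin{proof}
Nontrivial unipotent matrices have infinite order, so we may assume that $\psi$ fixes no nontrivial element of $F$. The Zariski closure $\mathbf F$ of $F$ is a connected unipotent group with $\psi(\mathbf F)\subset\mathbf F$, and $\mathbf F(\Q)$ is the Mal'cev completion of $F$. So every element of $\mathbf F(\Q)$ has a positive power in $F$. It follows that $1$ is not an eigenvalue of $\psi$ on the Lie algebra of $\mathbf F$.

Intersecting $F$ with the lower central series of $\mathbf F$ gives a $\psi$-invariant central series of $F$. Each factor $A$ is torsion-free abelian of finite rank, and $\psi-1$ is injective on it. Hence $\psi-1$ satisfies an integer polynomial with constant term $c\neq0$ on $A$. Thus $(\psi-1)A$ contains $cA$ and has finite index in $A$.

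Call $x,y\in F$ \emph{twisted conjugate} if $y=h^{-1}x\psi(h)$ for some $h\in F$. If $A$ is an invariant central subgroup, then at most $[A:(\psi-1)A]$ classes in $F$ lie over each class in $F/A$. By induction along the central series, $F$ has finitely many twisted conjugacy classes.

The elements $x_i:=g^{-i}\psi(g^i)$, $i\in\Z$, lie in $F$. So there are $i\neq l$ and $h\in F$ with $hx_i=x_l\psi(h)$. For $y:=g^lhg^{-i}$ we get
\[
\psi(y)=g^lx_l\,\psi(h)\,x_i^{-1}g^{-i}=g^lhg^{-i}=y .
\]
Since $y\equiv g^{l-i}$ modulo $F$, the element $y$ has infinite order.
\end{proof}

\begin{corollary}\label{cor:solvable}
Suppose $M$ is finitely generated and virtually solvable, and no element of infinite order in $M$ commutes with a positive power of $\tau$. Then $M$ is virtually nilpotent.
\end{corollary}
\begin{proof}
Let $\mathbf M$ be the identity component of the Zariski closure of $M$. It is solvable, and $\tau\mathbf M\tau^{-1}\subset\mathbf M$. Comparing dimensions shows that $\tau$ normalises $\mathbf M$. Replacing $M$ by its subgroup $M\cap\mathbf M$ of finite index, we may assume $M\subset\mathbf M$.

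By the Lie--Kolchin theorem, the composition factors of $\overline\Q^{\,m}$ under $\mathbf M$ are characters, and their common kernel is the unipotent radical $\mathbf U$. Conjugation by $\tau$ permutes these finitely many characters. After replacing $\tau$ by a power, we may therefore assume that $\psi$ is trivial on $\mathbf M/\mathbf U$.

Put $F:=M\cap\mathbf U$. Then $\psi(g)\in gF$ for all $g\in M$. By Proposition~\ref{prop:fixed}, the finitely generated abelian group $M/F$ is torsion, and hence finite. Since $F$ is nilpotent, the claim follows.
\end{proof}

\section{Open questions}\label{sec:questions}

We close with three problems suggested by Theorem~\ref{thm:main}.

\begin{question}\label{que:free}
Can the alternative hypotheses in Theorem~\ref{thm:main}~(4) be dropped?
\end{question}

By Theorem~\ref{thm:main}~(2), a counterexample would be, up to a finite kernel, a subgroup of $\GL_m(\Q)$ that contains a non-abelian free group and on which $\varphi$ is conjugation by a matrix. By Proposition~\ref{prop:fixed}, no power of $\varphi$ could fix an element of infinite order in its quotient by the unipotent radical. The main difficulty seems to lie in the next question.

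\begin{question}
Does $\IMG(f)$ always contain a nontrivial translation of $W$?
\end{question}

\begin{question}
The nilpotent Lie algebras $\mathfrak c_p$ are $p$-adic invariants of $f$. For a closed aspherical manifold $X$, are they accounted for by nilmanifolds occurring as fibres or bases in an iterated fibration of a finite cover of $X$?
\end{question}

\end{document}
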